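\documentclass[reqno]{amsart}
\usepackage[scale=0.75,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newcommand{\A}{\mathcal{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathbf{e}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\theoremstyle{plain}
\newtheorem{Teo}{Theorem}[section]
\newtheorem{lemma}[Teo]{Lemma}
\newtheorem{prop}[Teo]{Proposition}
\newtheorem{Cor}[Teo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[Teo]{Remark}

\title{A quantitative Lawson--Osserman theorem in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the first variation of any two-dimensional Lipschitz graph, in any codimension, is bounded as a measure by its vertical part. If the vertical part is in $L^p$ with $1<p<\infty$, the graph is of class $W^{2,p}$. Both statements persist for integrands close to the area. As applications we obtain the Lawson--Osserman conjecture for surfaces in Riemannian manifolds, and its analogue for the mean curvature flow of surfaces, whose Lipschitz weak solutions are smooth outside a countable set.
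\end{abstract}

\maketitle

\noindent{\sc MSC (2020): 35B65, 49Q05, 53A10, 53E10.}

\section{Introduction}

For $X\in\R^{n\times m}$ put
\[
g=I+X^TX,\qquad \A(X)=\sqrt{\det g},\qquad B(X)=\A(X)g^{-1},
\]
so that $D\A(X)=XB(X)$. The graph of a Lipschitz map $u:B_1\subset\R^m\to\R^n$ has area $\int\A(Du)$. Its first variation has a vertical part $\dv D\A(Du)$, produced by outer variations, and a horizontal part $\dv B(Du)$, produced by inner variations. For smooth maps the chain rule gives
\begin{equation}\label{chain}
\dv B(Du)=-Du^T\dv D\A(Du).
\end{equation}
For Lipschitz maps the right side has no meaning in general. Lawson and Osserman \cite[Conjecture 2.1]{LO} conjectured that one consequence of \eqref{chain} survives: if the vertical part vanishes, so does the horizontal part.

Hirsch, Mooney and Tione \cite{HMT} proved this for $m=2$. In \cite{HMT2} they showed further that $u\in W^{2,p}_{\loc}$ when $m=2$ and the vertical part is in $L^p$ with $p>2$. Both proofs establish that $Du$ is continuous, which is false for $p\le2$. This leaves out the two cases that arise most often in geometry: $p=2$, the energy class for mean curvature flow, and measures, the class used in the theory of varifolds. Our main result covers the whole range.

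\begin{Teo}\label{main}
Let $u:B_1\subset\R^2\to\R^n$ satisfy $|Du|\le\Lambda$, and let $\mu=\dv D\A(Du)$.
\begin{enumerate}[(i)]
\item If $\mu$ is a Radon measure, then so is $\dv B(Du)$, and
\[
|\dv B(Du)|\le C(n,\Lambda)\,|\dv D\A(Du)|\qquad\text{as measures on }B_1.
\]
\item If $\mu\in L^p$ for some $1<p<\infty$, then $u\in W^{2,p}_{\loc}$.
\end{enumerate}
\end{Teo}

Thus a two-dimensional Lipschitz graph is a varifold of locally bounded first variation as soon as its vertical first variation is locally bounded. If $\mu\in L^1$, part (i) shows that the graph has a generalized mean curvature vector. This vector is normal to the graph \cite[Chapter 5]{Br}, so \eqref{chain} holds exactly.

The case $p=2$ lets us treat the parabolic form of the conjecture. The vertical part of the mean curvature flow equation is
\begin{equation}\label{flow}
\dv D\A(Du)=\A(Du)\,(I+Du\,Du^T)^{-1}\partial_tu,
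\end{equation}
where $D$ denotes the gradient in the space variables.

\begin{Teo}\label{mcf}
Let $u\in W^{1,2}_{\loc}(B_1\times(0,1),\R^n)$, $B_1\subset\R^2$, be a distributional solution of \eqref{flow} with $Du\in L^\infty$. Then $D^2u\in L^2_{\loc}$, the graphs of $u(\cdot,t)$ form a Brakke flow for which Brakke's inequality is an equality, and $u$ is smooth outside a closed countable subset of $B_1\times(0,1)$.
\end{Teo}

The proof of Theorem \ref{main} is stable under perturbation. This gives the following.

\begin{Teo}\label{stable}
Let $u:B_1\subset\R^2\to\R^n$ satisfy $|Du|\le\Lambda$. Then $u$ is smooth if it is critical under outer variations for either of the following energies:
\begin{enumerate}[(i)]
\item $\int F(Du)$, where $F$ is smooth and $|D^2F-D^2\A|\le\delta(n,\Lambda)$ on $\{|X|\le\Lambda\}$;
\item the area of the graph in an arbitrary smooth Riemannian metric on $B_1\times\R^n$.
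\end{enumerate}
\end{Teo}

\begin{rem}
Tione \cite{T} proved the analogue of (i) for maps that are critical under both outer and inner variations. Some closeness to the area is needed. Smooth strongly quasiconvex and polyconvex integrands can have Lipschitz outer critical points that are nowhere $C^1$ \cite{MS,Sz}, and even minimizers can be singular in the plane \cite{GuT}.
\end{rem}

\begin{rem}
We do not know whether the singular set in Theorem \ref{mcf} is empty. The proof shows that a singular point would produce a non-flat entire self-shrinking graph over $\R^2$ with bounded gradient. We also do not settle the conjecture for $m\ge3$. Our only result there concerns one-homogeneous maps on $\R^3$ (Corollary \ref{cones}).
\end{rem}

The proofs rest on one algebraic inequality. To a matrix $X\in\R^{n\times2}$ we attach the complex matrix $\alpha(X)=\frac12(X+iD\A(X)J)$, where $J$ is a rotation by a right angle. The outer variation equations say that $\alpha(Du)$ is a gradient. For every $A$ we exhibit a quadratic null Lagrangian $Q_A$ such that
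\[
Q_A\big(\alpha(X)-\alpha(A)\big)\ge c\,|X-A|^2\qquad\text{whenever }|X|,|A|\le\Lambda .
\]
This replaces the monotonicity of $D\A$, which fails for $n\ge2$, and it yields a Caccioppoli inequality without any inner variation. The use of minors for such a purpose goes back to \v Sver\'ak \cite{Sv}. The inequalities for the area in \cite{T} also involve $B$, and so they need the inner variation equations.

Combining the Caccioppoli inequality with the theorem of \cite{HMT}, we obtain an excess decay estimate that holds for every Lipschitz map and has no smallness hypothesis. It controls the quadratic error made in linearizing the equation, even where $Du$ is discontinuous. Part (i) of Theorem \ref{main} then follows from a commutator estimate of the type in \cite{CET}, and part (ii) from linear singular integral theory.

Section \ref{s:pre} fixes notation. In Section \ref{s:strategy} we deduce Theorems \ref{main} and \ref{stable}(i) from the decay estimate. The algebraic inequality is proved in Section \ref{s:alg} and the decay estimate in Section \ref{s:decay}. Sections \ref{s:riem} and \ref{s:flow} treat Riemannian metrics and mean curvature flow.

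\section{Preliminaries and notation}\label{s:pre}

\subsection{Notation}
From now on $m=2$. We fix $n$ and $\Lambda$, and put $K=\{X\in\R^{n\times2}:|X|\le\Lambda\}$. We write $\Lip_\Lambda(\Omega)$ for the locally Lipschitz maps $u:\Omega\to\R^n$ with $Du\in K$ a.e. Divergences are taken row by row. The mean of $f$ over $B_r(x)$ is $(f)_{x,r}$, and $f_\eps=f*\rho_\eps$ is a standard mollification. The excess of $u$ is
\[
E(x,r)=\fint_{B_r(x)}|Du-(Du)_{x,r}|^2 .
\]

\subsection{The integrands}
A smooth function $F:\R^{n\times2}\to\R$ is \emph{$\delta$-close to the area} if $|D^2F-D^2\A|\le\delta$ on $K$. Let
\[
B_F(X)=F(X)I-X^TDF(X).
\]
Then $B_\A=B$, and $\dv B_F(Du)=-Du^T\dv DF(Du)$ for smooth $u$. The area satisfies the Legendre--Hadamard condition uniformly on $K$ \cite[Lemma 6.7]{T}. Hence so does $F$ when $\delta$ is small, as we always assume. We use the estimates for constant coefficient systems and the Schauder theory under this condition as in \cite[Chapters 4 and 5]{GM}.

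For $A,X\in K$ we write
\begin{equation}\label{taylor}
DF(X)=DF(A)+D^2F(A)(X-A)+N_A(X),\qquad |N_A(X)|\le C|X-A|^2,
\end{equation}
and $L_Aw=\dv(D^2F(A)Dw)$. If $u\in\Lip_\Lambda(\Omega)$ and $\mu=\dv DF(Du)$, then
\begin{equation}\label{lin}
L_Au=\mu-\dv N_A(Du).
\end{equation}

\subsection{Exact solutions}
We need the theorem of Hirsch, Mooney and Tione in the following form.

\begin{lemma}\label{exact}
If $u\in\Lip_\Lambda(B_1)$ and $\dv D\A(Du)=0$, then $E(0,\theta)\le C(n,\Lambda)\,\theta^2E(0,1)$ for all $\theta\le\frac12$.
\end{lemma}

\begin{proof}
By \cite[Theorem 1.1]{HMT}, $u$ is smooth. So each component solves the uniformly elliptic equation $g^{ij}\partial_{ij}u^l=0$. The Morrey--Nirenberg estimate in two variables \cite[Theorem 12.4]{GT} bounds a H\"older norm of $Du$, and thus of $g^{ij}$, on $B_{3/4}$. Schauder estimates now give $\|D^2u\|_{L^\infty(B_{1/2})}\le C\|u-\ell\|_{L^2(B_1)}$ for every affine map $\ell$. The claim follows from the Poincar\'e inequality.
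\end{proof}

\section{Main theorem and strategy}\label{s:strategy}

Theorems \ref{main} and \ref{stable}(i) are contained in the following statement.

\begin{Teo}\label{MT}
There is $\delta=\delta(n,\Lambda)>0$ with the following property. Let $F$ be $\delta$-close to the area, $u\in\Lip_\Lambda(B_1)$ and $\mu=\dv DF(Du)$.
\begin{enumerate}[(i)]
\item If $\mu$ is a Radon measure, then $|\dv B_F(Du)|\le C|\mu|$ as measures on $B_1$.
\item If $\mu\in L^p(B_1)$ with $1<p<\infty$, then
\[
\|D^2u\|_{L^p(B_{1/2})}\le C\big(E(0,1)^{1/2}+\|\mu\|_{L^p(B_1)}\big).
\]
\item If $\mu=0$, then $u$ is smooth.
\end{enumerate}
The constants depend only on $n,\Lambda,F$ and, in (ii), on $p$.
\end{Teo}

We measure the failure of $u$ to be outer critical on a ball by
\[
R(x,r)=\inf\Big\{\fint_{B_r(x)}|G|^2:\ G\in L^2(B_r(x),\R^{n\times2}),\ \dv G=\mu\text{ in }B_r(x)\Big\}.
\]
The next proposition is the main step. Its proof occupies Sections \ref{s:alg} and \ref{s:decay}.

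\begin{prop}\label{decay}
There are $\delta>0$, $\theta\in(0,\frac14)$ and $C$, depending only on $n$ and $\Lambda$, such that the following holds. If $F$ is $\delta$-close to the area and $u\in\Lip_\Lambda(B_r(x))$, then
\begin{equation}\label{eq:decay}
E(x,\theta r)\le\theta^{3/2}E(x,r)+CR(x,r).
\end{equation}
\end{prop}

To apply it we need bounds on $R$.

\begin{lemma}\label{residual}
We always have $R(x,r)\le C$. If $\mu$ is a measure, or a function in $L^q$ with $q>1$, then respectively
\[
R(x,r)\le C\,\frac{|\mu|(B_r(x))}{r},\qquad R(x,r)\le C_q\,r^2\Big(\fint_{B_r(x)}|\mu|^q\Big)^{2/q}.
\]
\end{lemma}

\begin{proof}
By scaling, let $B_r(x)=B_1$. For the first bound take $G=DF(Du)-DF(0)$. For the others take $G=Dh$, where $h\in W^{1,2}_0(B_1)$ solves $\Delta h=\mu$. Then $\int|Dh|^2=-\langle\mu,h\rangle$.

Since $\mu$ is the divergence of a bounded field, $|h|\le C$ by \cite[Theorem 8.16]{GT}. Approximating $h$ in $W^{1,2}$ by uniformly bounded test functions gives $\int|Dh|^2\le C|\mu|(B_1)$. The last bound follows from the embedding $W^{1,2}_0\subset L^{q'}$.
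\end{proof}

\begin{proof}[Proof of Theorem \ref{MT}]
\mbox{}

\smallskip\noindent\fbox{Step 1: proof of (i).}
Let $V\Subset B_1$ be open, let $\Phi\in C_c^\infty(V,\R^2)$ with $|\Phi|\le1$, and let $W$ be the support of $\Phi$. Choose $0<r_0<\operatorname{dist}(W,\partial V)$ and put
\[
r_k=\theta^kr_0,\qquad a_k=\frac1{r_k}\int_WE(x,r_k)\,dx .
\]
By Fubini's theorem, $\int_W|\mu|(B_{r_k}(x))\,dx\le\pi r_k^2|\mu|(V)$. Integrating \eqref{eq:decay} and using Lemma \ref{residual}, we get $a_{k+1}\le\theta^{1/2}a_k+C|\mu|(V)$. Therefore
\begin{equation}\label{besov}
\limsup_{k\to\infty}a_k\le C|\mu|(V).
\end{equation}

Let $\eps=r_k$, $x\in W$ and $A=Du_\eps(x)\in K$. By the chain rule and \eqref{lin},
\[
\dv DF(Du_\eps)(x)=L_Au_\eps(x)=\mu_\eps(x)-\int N_A(Du(y))\,\nabla\rho_\eps(x-y)\,dy .
\]
Since $\fint_{B_\eps(x)}|Du-A|^2\le CE(x,\eps)$, the last integral is bounded by $CE(x,\eps)/\eps$. As $u_\eps$ is smooth, it follows that
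\[
\Big|\int\langle B_F(Du_\eps),D\Phi\rangle\Big|\le\Lambda\int_W|\dv DF(Du_\eps)|\le\Lambda|\mu|(V)+Ca_k .
\]
Let $k\to\infty$ and use \eqref{besov}. We obtain $|\dv B_F(Du)|(V)\le C|\mu|(V)$ for every open $V\Subset B_1$, which is (i).

\smallskip\noindent\fbox{Step 2: a pointwise bound for the quadratic error.}
Let $\mu\in L^p(B_1)$, extended by zero, and write $E_1=E(0,1)$. Fix $q\in(1,p)$ and put $\mu^*=(\mathcal M|\mu|^q)^{1/q}$, where $\mathcal M$ is the Hardy--Littlewood maximal operator. Then $\|\mu^*\|_p\le C\|\mu\|_p$. We claim that at every Lebesgue point $x\in B_{1/2}$ of $Du$,
\begin{equation}\label{S}
S(x):=\int_{B_1}\frac{|Du(y)-Du(x)|^2}{|y-x|^3}\,dy\le C\big(E_1+\mu^*(x)\big).
\end{equation}

Put $r_k=\theta^k/2$ and $e_k=E(x,r_k)/r_k$. Proposition \ref{decay} and Lemma \ref{residual} give
\[
e_{k+1}\le\theta^{1/2}e_k+C\min\big\{r_k^{-1},\,r_k\,\mu^*(x)^2\big\}.
\]
Splitting the sum where $r_k\mu^*(x)$ crosses $1$, we see that the minima add up to at most $C\mu^*(x)$. Hence
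\[
\sum_ke_k\le C\big(E_1+\mu^*(x)\big).
\]
Next, $|(Du)_{x,r_k}-Du(x)|\le C\sum_{j\ge k}(e_jr_j)^{1/2}$. By the Cauchy--Schwarz inequality,
\[
\frac1{r_k}\fint_{B_{r_k}(x)}|Du-Du(x)|^2\le C\sum_{j\ge k}\theta^{(j-k)/2}e_j .
\]
Summing over $k$ bounds the part of $S(x)$ coming from $B_{r_0}(x)$ by $C\sum_je_j$. The remaining part is at most $CE_1+C\fint_{B_{r_0}(x)}|Du-Du(x)|^2$. This proves \eqref{S}.

\smallskip\noindent\fbox{Step 3: proof of (ii) and (iii).}
For $A\in K$, let $T_A$ be the Fourier multiplier operator with $D^2\varphi=T_AL_A\varphi$ for all $\varphi\in C_c^\infty(\R^2,\R^n)$. By the Legendre--Hadamard condition, its symbol is homogeneous of degree zero in the frequency $\xi$, and smooth in $(A,\xi)$ for $\xi\ne0$. So its kernel is smooth and homogeneous of degree $-2$ away from the origin. Consequently $T_A(\psi_\eps)=k_{A,\eps}*\psi$, where
\begin{equation}\label{kernel}
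|k_{A,\eps}(z)|\le C|z|^{-2},\qquad|Dk_{A,\eps}(z)|\le C|z|^{-3},
\end{equation}
uniformly in $A$ and $\eps$.

The operator $T^*\psi=\sup_{A\in K}|T_A\psi|$ satisfies $\|T^*\psi\|_p\le C\|\psi\|_p$ for $\psi\in C_c^\infty$. Indeed, the Sobolev embedding in the variable $A$ gives
\[
(T^*\psi)^p\le C\sum_{|\beta|\le2n}\int_K|\partial_A^\beta T_A\psi|^p\,dA,
\]
and the Mikhlin theorem applies to each $\partial^\beta_AT_A$.

Take $\eta\in C^\infty_c(B_1)$ with $\eta=1$ on $B_{3/4}$, and an affine map $\ell$ with $\|u-\ell\|_{W^{1,2}(B_1)}\le CE_1^{1/2}$. Put $w=\eta(u-\ell)$. Fix a Lebesgue point $x\in B_{1/2}$ and let $A=Du(x)$. By \eqref{lin},
\[
L_Aw=\eta\mu-\dv\big(\eta N_A(Du)\big)+h_A,
\]
where $h_A$ collects the terms containing derivatives of $\eta$. It vanishes on $B_{3/4}$, and $\|h_A\|_{L^1}\le C(E_1^{1/2}+S(x))$.

Now mollify at a scale $\eps<\frac14$, apply $T_A$, and evaluate at $x$. By \eqref{taylor} and \eqref{kernel},
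\[
|D^2u_\eps(x)|\le T^*\big((\eta\mu)_\eps\big)(x)+CS(x)+CE_1^{1/2}.
\]
Take $L^p$ norms over $B_{1/2}$, use \eqref{S} and $E_1\le CE_1^{1/2}$, and let $\eps\to0$. This proves (ii).

If $\mu=0$, then (ii) applied on small balls gives $u\in C^{1,\gamma}_{\loc}$ for all $\gamma<1$. Schauder theory gives (iii).
\end{proof}

\section{An algebraic inequality}\label{s:alg}

For a complex row vector $\beta\in\C^{1\times2}$ let
\[
[\beta]=\det\begin{pmatrix}\re\beta\\ \im\beta\end{pmatrix}
\]
be the Jacobian of the corresponding real linear map $\R^2\to\C$. Then
\begin{equation}\label{jac}
\big[a\beta+\overline{b\beta}\,\big]=(|a|^2-|b|^2)\,[\beta]\qquad\text{for }a,b\in\C.
\end{equation}
For $Z\in\C^{n\times2}$, let $[Z]$ be the sum of the brackets of its rows. Thus $[\zeta\beta]=|\zeta|^2[\beta]$ for a column $\zeta\in\C^n$, and $\int[D\psi]=0$ for every compactly supported $\psi\in W^{1,2}(\R^2,\C^n)$. A dot denotes the complex bilinear product on $\C^n$. Finally, set
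\[
J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad\ee=(1,i),\qquad\alpha_F(X)=\tfrac12\big(X+iDF(X)J\big),\qquad\alpha=\alpha_\A .
\]
The first lemma is a pointwise form of the Weierstrass representation.

\begin{lemma}\label{weier}
There are continuous functions $\zeta(X)\in\C^n$ and $\gamma(X)\in\C^{1\times2}$ such that, with $q=\zeta\cdot\zeta$,
\begin{equation}\label{eq:weier}
\alpha(X)=\zeta\gamma,\qquad\ee=\gamma-\overline{q\gamma},\qquad|q|<1,\qquad[\gamma]\ge1 .
\end{equation}
Moreover $|X-A|\le C(n,\Lambda)|\zeta(X)-\zeta(A)|$ for $X,A\in K$.
\end{lemma}

\begin{proof}
The matrix $B=B(X)$ is symmetric and positive, with $\det B=1$. Hence $(BJ)^2=-I$ and $J^TBJ=B^{-1}$. It follows that $\Pi=\frac12(I+iBJ)$ is a projection of rank one, with
\[
\Pi+\overline\Pi=I,\qquad \alpha(X)=X\Pi,\qquad 4\,\Pi^TB^{-1}\Pi=B^{-1}-J^TBJ=0 .
\]

For a real row $\xi\neq0$ we have $[\xi\Pi]=\frac14\xi B\xi^T>0$. So the row space of $\Pi$ is spanned by some $\gamma'$ with $[\gamma']>0$. Write $\ee\Pi=a\gamma'$ and $\bar\ee\Pi=b\gamma'$. Then $\ee=a\gamma'+\overline{b\gamma'}$, and $[\ee]=1$ forces $|a|>|b|$ by \eqref{jac}.

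Put $\gamma=\ee\Pi$ and $q=-b/a$, and define $\zeta$ by $X\Pi=\zeta\gamma$. These depend continuously on $X$. They satisfy \eqref{eq:weier}, since $1=(1-|q|^2)[\gamma]$.

To identify $q$, note that $I=\frac12(\ee^T\bar\ee+\bar\ee^T\ee)$ and that $I+X^TX$ is a multiple of $B^{-1}$. Therefore
\[
0=\Pi^T(I+X^TX)\Pi=(-q+\zeta\cdot\zeta)\,\gamma^T\gamma,
\]
so $q=\zeta\cdot\zeta$.

Finally, \eqref{eq:weier} gives $\gamma=(\ee+\bar q\,\bar\ee)/(1-|q|^2)$. Hence $X=2\re(\zeta\gamma)$ is a smooth function of $\zeta$ on the open set $\{|\zeta\cdot\zeta|<1\}$. It is therefore Lipschitz on the compact subset $\zeta(K)$.
\end{proof}

Let $P_A$ be the Hermitian orthogonal projection of $\C^n$ onto $\C\,\zeta(A)$. For a constant $M$, define
\[
Q_A(Z)=[P_AZ]+M\,[(I-P_A)Z],\qquad Z\in\C^{n\times2}.
\]
This is a real quadratic form whose coefficients are bounded in terms of $n$ and $M$. It satisfies $\int Q_A(D\psi)=0$ for every compactly supported $\psi\in W^{1,2}$.

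\begin{prop}\label{alg}
There are positive constants $M,c,\delta_0$, depending only on $n$ and $\Lambda$, such that for every $F$ that is $\delta_0$-close to the area,
\begin{equation}\label{eq:alg}
Q_A\big(\alpha_F(X)-\alpha_F(A)\big)\ge c\,|X-A|^2\qquad\text{for all }X,A\in K.
\end{equation}
\end{prop}

\begin{proof}
The matrices $\alpha_F(X)-\alpha_F(A)$ and $\alpha(X)-\alpha(A)$ differ by at most $\delta_0|X-A|$, and the second has norm at most $C|X-A|$. So it suffices to treat $F=\A$.

By compactness there are $k<1$ and $L$ such that $|q|\le k$ and $|\zeta|\le L$ on $K$. Write $\zeta,\gamma,q$ for the values at $X$, and $\zeta_0,\gamma_0,q_0$ for those at $A$. Put $Z=\zeta\gamma-\zeta_0\gamma_0$ and $M=1+4L^4(1-k)^{-2}$. By Lemma \ref{weier}, it is enough to show that
\begin{equation}\label{goal}
Q_A(Z)\ge(1-k)\,|\zeta-\zeta_0|^2 .
\end{equation}

If $\zeta_0=0$, then $Q_A(Z)=M|\zeta|^2[\gamma]$ and \eqref{goal} is clear. Otherwise write $\zeta=t\zeta_0+\zeta'$, with $t\in\C$ and $P_A\zeta'=0$. Setting $\beta=t\gamma-\gamma_0$, we have
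\begin{equation}\label{split}
Q_A(Z)=|\zeta_0|^2[\beta]+M|\zeta'|^2[\gamma].
\end{equation}
Both $\gamma_0-\overline{q_0\gamma_0}$ and $\gamma-\overline{q\gamma}$ equal $\ee$. Hence
\[
\beta-\overline{q_0\beta}=(t-1)\gamma+\overline{(q-tq_0)\gamma}.
\]
Taking brackets and using \eqref{jac},
\begin{equation}\label{beta}
(1-|q_0|^2)\,[\beta]=\big(|t-1|^2-|q-tq_0|^2\big)[\gamma].
\end{equation}

Now $q=t^2q_0+\sigma$, where $\sigma=(\zeta+t\zeta_0)\cdot\zeta'$ satisfies $|\sigma|\le2L|\zeta'|$. This gives two expressions for the same number:
\[
q-tq_0=t(t-1)q_0+\sigma\qquad\text{and, if }t\neq0,\qquad q-tq_0=\frac{(t-1)q+\sigma}{t}.
\]
Use the first when $|t|\le1$ and the second when $|t|>1$. In both cases $|q-tq_0|\le k|t-1|+2L|\zeta'|$, and so
\[
|q-tq_0|^2\le k|t-1|^2+\frac{4L^2}{1-k}|\zeta'|^2 .
\]
Since $1-k\le1-|q_0|^2\le1$, the identities \eqref{split} and \eqref{beta} give
\[
Q_A(Z)\ge\Big((1-k)|\zeta_0|^2|t-1|^2+\Big(M-\frac{4L^4}{(1-k)^2}\Big)|\zeta'|^2\Big)[\gamma].
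\]
This implies \eqref{goal}, because $|\zeta-\zeta_0|^2=|\zeta_0|^2|t-1|^2+|\zeta'|^2$ and $[\gamma]\ge1$.
\end{proof}

\begin{rem}
The relation $q=\zeta\cdot\zeta$ says that the Hopf differentials of the horizontal and vertical coordinates cancel. The estimate for $q-tq_0$ is a form of the ellipticity of the Hopf differential on quasiconformal matrices. In \cite{HMT2} this ellipticity is used after passing to isothermal coordinates. Inequality \eqref{eq:alg} holds in the original coordinates, which is why it tolerates rough right sides and perturbations of the integrand.
\end{rem}

\section{Decay of the excess}\label{s:decay}

In this section, constants depend only on $n$ and $\Lambda$, and all integrands are $\delta_0$-close to the area.

Suppose that $u\in\Lip_\Lambda(B_1)$ and $\dv DF(Du)=\dv G$ with $G\in L^2(B_1)$. The rows of $(DF(Du)-G)J$ are then curl free. So for each $A\in K$ there is $U^A\in W^{1,2}(B_1,\C^n)$, unique up to a constant, with
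\begin{equation}\label{pot}
DU^A=2\big(\alpha_F(Du)-\alpha_F(A)\big)-iGJ .
\end{equation}
Note that $\re DU^A=Du-A$.

\begin{lemma}\label{cacc}
For all $A\in K$, $b\in\C^n$ and $r\le\frac12$,
\[
\int_{B_r}|Du-A|^2\le\frac{C}{r^2}\int_{B_{2r}}|U^A-b|^2+C\int_{B_{2r}}|G|^2 .
\]
\end{lemma}

\begin{proof}
Let $U=U^A-b$. We have $|DU|\le C|Du-A|+|G|$. Proposition \ref{alg} and Young's inequality therefore give $Q_A(DU)\ge c|DU|^2-C|G|^2$. For a cutoff $\eta$ between $B_r$ and $B_{2r}$,
\[
0=\int Q_A(D(\eta U))\ge\frac c2\int\eta^2|DU|^2-C\int\eta^2|G|^2-C\int|U|^2|D\eta|^2 .\qedhere
\]
\end{proof}

The next lemma is essentially \cite[Theorem 1.3]{HMT2}. We give a short proof based on Section \ref{s:alg}.

\begin{lemma}\label{comp}
Let $u_j\in\Lip_\Lambda(B_1)$ satisfy $\dv D\A(Du_j)=\dv G_j$, with $G_j\to0$ in $L^2$. Then along a subsequence $Du_j\to Du$ in $L^2(B_1)$, where $\dv D\A(Du)=0$.
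\end{lemma}

\begin{proof}
Along a subsequence, $Du_j$ generates a Young measure $(\nu_x)$ supported in $K$; see \cite{Mu}. It suffices to show that $\nu=\nu_x$ is a Dirac mass for a.e.\ $x$. Let $\alpha_*=\int\alpha\,d\nu$.

By \eqref{pot}, $\alpha(Du_j)$ is a gradient up to an error that tends to zero in $L^2$. The weak continuity of minors gives, for a.e.\ $x$,
\begin{equation}\label{commute}
\int\mathcal Q(\alpha(X))\,d\nu(X)=\mathcal Q(\alpha_*)
\end{equation}
for every linear combination $\mathcal Q(Z)$ of the $2\times2$ minors of the real matrix with blocks $\re Z$ and $\im Z$.

The complex $2\times2$ minors of $\alpha(X)=\zeta\gamma$ vanish. By \eqref{commute}, so do those of $\alpha_*$. Hence there is a Hermitian projection $P$ onto a complex line with $(I-P)\alpha_*=0$. Applying \eqref{commute} to $[(I-P)Z]$ gives
\[
\int|(I-P)\zeta|^2\,[\gamma]\,d\nu=0 .
\]
So $\zeta$ maps the support of $\nu$ into that line.

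Let $X\ne A$ be in the support, labelled so that $A\neq0$. Then $P_A=P$, and \eqref{eq:alg} reads $[\alpha(X)-\alpha(A)]\ge c|X-A|^2$. This inequality is symmetric in $X$ and $A$. Integrating it and using \eqref{commute} once more,
\[
c\iint|X-A|^2\,d\nu(X)\,d\nu(A)\le2\int[\alpha]\,d\nu-2[\alpha_*]=0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{decay}]
By scaling, let $B_r(x)=B_1$. We will choose $\theta$ in terms of $n$ and $\Lambda$. Suppose that no $\delta$ and $C$ work for a given $\theta\in(0,\frac14)$. Then there are integrands $F_j$ that are $\frac1j$-close to the area, and maps $u_j\in\Lip_\Lambda(B_1)$, with
\begin{equation}\label{contra}
E_j(0,\theta)>\theta^{3/2}\eps_j^2+jR_j(0,1),\qquad\text{where }\eps_j^2=E_j(0,1).
\end{equation}
We may normalize $DF_j(0)=0$, so that $DF_j\to D\A$ uniformly on $K$.

Since $E_j(0,\theta)\le\theta^{-2}\eps_j^2$, we have $\eps_j>0$ and $R_j(0,1)/\eps_j^2\to0$. Choose $G_j$ with $\dv G_j=\dv DF_j(Du_j)$ and $\|G_j\|_{L^2}/\eps_j\to0$. Passing to a subsequence, $\eps_j\to\eps$.

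\smallskip\noindent\fbox{Case 1: $\eps>0$.}
By Lemma \ref{comp}, a subsequence of $Du_j$ converges in $L^2$ to the gradient of an exact solution with $E(0,1)=\eps^2$. Lemma \ref{exact} and \eqref{contra} give $\theta^{3/2}\le C\theta^2$.

\smallskip\noindent\fbox{Case 2: $\eps=0$.}
Put $A_j=(Du_j)_{0,1}$ and $A_j'=(Du_j)_{0,\theta}$. Both lie in $K$, and we may assume $A_j\to A$. Let $U_j$ be $\eps_j^{-1}$ times the potential \eqref{pot} of $u_j$ with reference matrix $A_j$, normalized to have mean zero. These maps are bounded in $W^{1,2}(B_1)$. So a subsequence converges weakly in $W^{1,2}$, and strongly in $L^2$, to some $U=w+iz$ with $\|U\|_{W^{1,2}}\le C$.

For $X\in K$,
\begin{equation}\label{linerr}
\big|DF_j(X)-DF_j(A_j)-D^2\A(A)(X-A_j)\big|\le C\big(\tfrac1j+|A_j-A|+|X-A_j|\big)|X-A_j| .
\end{equation}
With $X=Du_j$, the right side divided by $\eps_j$ tends to zero in $L^1$. Therefore
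\[
Dz=\big(D^2\A(A)Dw\big)J,\qquad\text{and so}\qquad\dv\big(D^2\A(A)Dw\big)=0 .
\]
This is a Legendre--Hadamard system with constant coefficients. Hence $|D^2U|\le C$ on $B_{1/2}$.

The potential of $u_j$ with reference matrix $A_j'$, divided by $\eps_j$, is
\[
U_j(y)-2\eps_j^{-1}\big(\alpha_{F_j}(A_j')-\alpha_{F_j}(A_j)\big)y .
\]
We have $(A_j'-A_j)/\eps_j\to(Dw)_{0,\theta}$. By \eqref{linerr}, this potential converges in $L^2$ to $U(y)-(DU)_{0,\theta}\,y$. On $B_{2\theta}$ the limit differs from $U(0)$ by at most $C\theta^2$. Lemma \ref{cacc} with $r=\theta$ now gives
\[
\limsup_{j\to\infty}\frac{E_j(0,\theta)}{\eps_j^2}\le C\theta^2 .
\]
By \eqref{contra}, again $\theta^{3/2}\le C\theta^2$.

\smallskip
In both cases $C$ depends only on $n$ and $\Lambda$. Choosing $\theta$ with $C\theta^{1/2}<1$ gives a contradiction.
\end{proof}

\section{Riemannian metrics}\label{s:riem}

\begin{proof}[Proof of Theorem \ref{stable}(ii)]
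Let $h$ be the metric and $\A_h(x,y,X)$ its area integrand for graphs. The hypothesis is
\begin{equation}\label{ELh}
\dv D_X\A_h(x,u,Du)=D_y\A_h(x,u,Du).
\end{equation}
Fix $x_0\in B_1$. All constants below are locally uniform in $x_0$. By the Cholesky factorization,
\[
h(x_0,u(x_0))=L^TL,\qquad L=\begin{pmatrix}L_1&0\\L_2&L_3\end{pmatrix},
\]
with $L_1\in\R^{2\times2}$ and $L_3\in\R^{n\times n}$ invertible. Then
\[
\A_h(x_0,u(x_0),X)=|\det L_1|\,\A\big((L_2+L_3X)L_1^{-1}\big).
\]

Define a Lipschitz map $\tilde u$ by $\tilde u(L_1(x-x_0))=L_2x+L_3u(x)$. Freezing the first two arguments on the left side of \eqref{ELh} gives
\[
\dv D\A(D\tilde u)=\dv G+f,\qquad|G(y)|\le C|y|,\quad|f|\le C .
\]
So $R(0,r)\le Cr^2$ for $\tilde u$. Iterating Proposition \ref{decay} with $F=\A$ gives $E(0,r)\le Cr^{3/2}$ for $\tilde u$, and hence $E(x_0,r)\le Cr^{3/2}$ for $u$.

By Campanato's criterion, $u\in C^{1,3/4}_{\loc}$. The system \eqref{ELh} satisfies the Legendre--Hadamard condition, so $u$ is smooth by Schauder theory.
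\end{proof}

Barbosa \cite{Ba} and Fischer-Colbrie \cite{FC} showed that a one-homogeneous map on $\R^3$ whose graph is smooth and minimal away from the origin is linear. Outer criticality is enough for this conclusion.

\begin{Cor}\label{cones}
A Lipschitz one-homogeneous map $u:\R^3\to\R^n$ with $\dv D\A(Du)=0$ is linear.
\end{Cor}

\begin{proof}
The map $\Psi(\omega,y)=(\omega,y)/\sqrt{1+|y|^2}$ identifies $\mathbb S^2\times\R^n$ with an open subset of $\mathbb S^{n+2}$. It sends the graph of $u|_{\mathbb S^2}$ to the link $\Sigma$ of the graph of $u$.

Let $\varphi:\mathbb S^2\to\R^n$ be Lipschitz, and put $V=(0,\varphi(x/|x|))$. Let $Z$ denote the position vector and let $\chi\in C^\infty_c(0,\infty)$. The first variation of the graph along the vertical field $\chi(|Z|)V$ vanishes. In polar coordinates this says that
\[
0=\int_\Sigma\big(\dv_\Sigma V-2\langle V,Z\rangle\big)=\int_\Sigma\dv_\Sigma\big(V-\langle V,Z\rangle Z\big).
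\]
Since $V-\langle V,Z\rangle Z=\sqrt{1+|u|^2}\,d\Psi(0,\varphi)$, the map $u|_{\mathbb S^2}$ is outer critical for the pulled back round metric. By Theorem \ref{stable}(ii), $u$ is smooth away from the origin. The theorem of \cite{Ba,FC} now applies.
\end{proof}

\section{Mean curvature flow}\label{s:flow}

By a \emph{weak solution} we mean a map $u\in W^{1,2}_{\loc}$ that satisfies $|Du|\le\Lambda$ and \eqref{flow}. Such a map is continuous, since it is Lipschitz in $x$ and H\"older continuous in $t$ with values in $L^2_{\loc}$. Let $M_t$ be the graph of $u(\cdot,t)$, let $H$ be its mean curvature vector, and let $Z$ be the position vector in $\R^{2+n}$.

\begin{lemma}\label{brakke}
A weak solution has $D^2u\in L^2_{\loc}$ and satisfies $\partial_tu=g^{ij}\partial_{ij}u$ a.e. For every smooth $\phi(Z,t)$ with compact support in the variable $x$,
\begin{equation}\label{eq:brakke}
\int_{M_{t_2}}\phi-\int_{M_{t_1}}\phi=\int_{t_1}^{t_2}\!\!\int_{M_t}\big(\partial_t\phi+\langle\nabla\phi,H\rangle-\phi|H|^2\big)\,dt .
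\end{equation}
Every locally bounded sequence of weak solutions has a subsequence that converges to a weak solution, both locally uniformly and as Brakke flows.
\end{lemma}

\begin{proof}
Apply Theorem \ref{MT}(ii) with $p=2$ to almost every time slice, and integrate in time. This bounds $D^2u$ in $L^2_{\loc}$ in terms of $\Lambda$ and $\|\partial_tu\|_{L^2}$. In particular, $t\mapsto Du(\cdot,t)$ is continuous in $L^2_{\loc}$.

Equation \eqref{flow} says that the normal vectors $H=(0,g^{ij}\partial_{ij}u)^\perp$ and $(0,\partial_tu)^\perp$ have the same vertical part. The vertical part of $(0,a)^\perp$ is $(I+Du\,Du^T)^{-1}a$. Hence $\partial_tu=g^{ij}\partial_{ij}u$ and $H=(0,\partial_tu)^\perp$.

For a smooth family of graphs with normal velocity $V=(0,\partial_tu)^\perp$,
\[
\frac{d}{dt}\int_{M_t}\phi=\int_{M_t}\big(\partial_t\phi+\langle\nabla\phi-\phi H,V\rangle\big).
\]
Mollifications of $u$ have bounded gradient, and their derivatives $\partial_t$ and $D^2$ converge in $L^2_{\loc}$. So the integrated identity passes to $u$. This is \eqref{eq:brakke}.

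Taking $\phi=\eta(x)^2$ in \eqref{eq:brakke} bounds $H$ in $L^2_{\loc}$ in terms of $\Lambda$. The same then holds for $\partial_tu$ and $D^2u$. Given a locally bounded sequence, we can therefore extract a subsequence for which $u_j\to u$ locally uniformly and, by interpolation, $Du_j\to Du$ in $L^2_{\loc}$. The limit solves \eqref{flow}.

Along a further subsequence, the area measures converge for a.e.\ $t$. They then converge for every $t$. Indeed, for $\phi=\psi(Z)^2$, identity \eqref{eq:brakke} shows that the functions $\int_{M^j_t}\phi-Ct$ are nonincreasing, and their limit is continuous.
\end{proof}

We use the following facts about integral Brakke flows. They come from Huisken's monotonicity formula \cite{Hu}, in the form given by White \cite{Wh}, and from Brakke's theory \cite{Br,KT,To}.
\begin{enumerate}[(a)]
\item The Gaussian density $\Theta$ exists at every space-time point. It is upper semicontinuous under joint convergence of flows and points.
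\item A tangent flow at $P$ is self-similar for $t<0$, with $2tH=Z^\perp$. Its density is maximal at the origin, where it equals $\Theta(P)$. If the maximum is also attained at $(Y,s)$, then $2(t-s)H=(Z-Y)^\perp$ for a.e.\ $t<s$.
\item A flow in $\R^{2+n}$ that is supported in a closed half-space stays in it at later times.
\item If unit density flows converge to a static plane of multiplicity one in a full space-time neighborhood of a point, then they are eventually smooth near that point, and they converge smoothly there.
\end{enumerate}
By Lemma \ref{brakke}, every tangent flow of a weak solution is the graph of an entire weak solution. The rest of the proof is a dimension reduction argument as in \cite{Wh}.

\begin{lemma}\label{spine}
Let $P$ be a point on the space-time graph of a weak solution $u$. Suppose that a tangent flow $U$ at $P$ attains its maximal density at a point $(Y,s)\ne(0,0)$. Then $u$ is smooth near $P$.
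\end{lemma}

\begin{proof}
For $t<0$ we have $U(x,t)=\sqrt{-t}\,v(x/\sqrt{-t})$, and the graph $\Sigma$ of $v$ satisfies $H=-Z^\perp/2$. The right side is locally bounded. By Theorem \ref{MT}(ii) and Schauder theory, $v$ is smooth. It solves
\begin{equation}\label{shr}
2g^{ij}\partial_{ij}v=Dv\,x-v .
\end{equation}

Subtracting the two identities in (b) gives $Y^\perp=2sH/\sqrt{-t}$ on $\Sigma$ for a.e.\ $t<\min\{0,s\}$. Hence $Y^\perp=0$ and $sH=0$ on $\Sigma$.

\smallskip\noindent\fbox{Case 1: $s\neq0$.}
Then $Z^\perp=0$ on $\Sigma$. So $v$ is smooth and one-homogeneous, and therefore linear.

\smallskip\noindent\fbox{Case 2: $s=0$.}
Then $Y\ne0$ is tangent to $\Sigma$ everywhere. So $v(x)=\ell(x)+w(\langle e,x\rangle)$, with $\ell$ linear and $e$ a unit vector. Put $\xi(\sigma)=\sigma w'(\sigma)-w(\sigma)$. Equation \eqref{shr} becomes $2aw''=\xi$, where $a=g^{ij}e_ie_j\in(0,1]$. Hence
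\[
\xi'=\frac{\sigma}{2a}\,\xi,\qquad\text{and so}\qquad|\xi(\sigma)|\ge|\xi(0)|\,e^{\sigma^2/4}.
\]
Since $\xi$ grows at most linearly, $\xi(0)=0$, and then $\xi\equiv0$. Again $v$ is linear.

\smallskip
In both cases the graph of $U$ is a fixed plane for $t\le0$. By (c), it stays inside that plane for $t>0$. Being an entire graph, it is the whole plane. Now (d) applies to the rescalings of $u$ that converge to $U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mcf}]
The singular set is closed by definition. In view of Lemma \ref{brakke}, it remains to show that it is countable.

Let $P$ be a singular point. We claim that $\Theta<\Theta(P)$ in a punctured neighborhood of $P$. Otherwise there are points $P_j\to P$, $P_j\neq P$, with $\Theta(P_j)\ge\Theta(P)$. Rescale around $P$ by the parabolic distance from $P_j$ to $P$. Along a subsequence we obtain a tangent flow, and the rescaled points converge to some $(Y,s)\ne(0,0)$. By (a) and (b), the tangent flow attains its maximal density at $(Y,s)$. By Lemma \ref{spine}, $P$ is regular, a contradiction.

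So every singular point is the unique maximum point of $\Theta$ in some ball with rational center and radius. There are only countably many such balls.
\end{proof}

\end{document}
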